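\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Zbar}{\overline{Z}}
\newcommand{\h}{\hat{h}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
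\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\End}{\mathrm{End}_d^N}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Prep}{\mathrm{Prep}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[A dynamical gap principle]{A dynamical gap principle and uniform Bogomolov-type bounds for general endomorphisms of $\bP^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N,d\ge2$, with $N=2$ or $d>N$. We prove that on a dense Zariski open set of degree $d$ endomorphisms of $\bP^N$, every subvariety of bounded degree and intermediate dimension has canonical height bounded below by a positive multiple of the height of the conjugacy class of the map. This holds over number fields and over function fields of characteristic zero, and it answers a question of Mavraki and Yap for general endomorphisms. We deduce the uniform dynamical Bogomolov and Manin--Mumford statements for these maps: the number of small points on any proper subvariety of bounded degree is uniformly bounded. The proof degenerates the endomorphism to a linear map and uses the Bogomolov property of algebraic tori.
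\end{abstract}

\maketitle

\section{Introduction}

Zhang's dynamical Manin--Mumford and Bogomolov conjectures \cite{Zha95,GTZ11} predict that preperiodic points, or points of arbitrarily small canonical height, can be Zariski dense in a subvariety only for a dynamical reason. For split maps of $(\bP^1)^n$ they are theorems \cite{GNY18,MSW23}, and uniform versions were recently obtained by Ji--Yap \cite{JY26} and DeMarco--Mavraki \cite{DM26}. Much less is known on $\bP^N$. Dujardin--Favre--Ruggiero \cite{DFR23} treat regular polynomial maps of the plane under a condition at infinity. Fakhruddin \cite{Fak14} showed that a proper subvariety contains only finitely many preperiodic points when the coefficients of the map are algebraically independent, a hypothesis which excludes all maps defined over number fields.

Mavraki and Yap \cite{MY25} proved a quantitative form of Zhang's fundamental inequality which reduces uniformity in these problems to a single estimate: a lower bound for the canonical height $\h_f(X)$ of a subvariety by a multiple of the height of $f$. They ask whether such a bound holds for all \emph{irreducible} endomorphisms \cite[Question 1.9]{MY25}. We prove it for \emph{general} endomorphisms, and for all of their subvarieties of bounded degree at once.

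Let $\End$ be the variety of degree $d$ endomorphisms of $\bP^N$, and let $K$ be $\bQ$ or a function field of characteristic zero. Since $\h_f(X)$ is invariant under changes of coordinates, it has to be compared with the smallest Weil height of a conjugate of $f$. We put
\[
h^+(f)=\max\Bigl\{h(2),\ \inf_{\gamma\in\mathrm{PGL}_{N+1}(\Kbar)}h(\gamma\circ f\circ\gamma^{-1})\Bigr\},
\]
where $h(2)=\log2$ if $K=\bQ$ and $h(2)=0$ otherwise. \textbf{Throughout, $N,d\ge2$, and either $N=2$ or $d>N$.}

\begin{theorem}[Dynamical gap principle]\label{gap}
For every $D\ge1$ there are a dense Zariski open set $U\subset\End$, defined over $\bQ$ and stable under conjugation, and a constant $c=c(N,d,D)>0$ with the following property. Let $K$ be $\bQ$ or a function field of characteristic zero and let $f\in U(\Kbar)$. Then every irreducible subvariety $X\subset\bP^N_{\Kbar}$ with $0<\dim X<N$ and $\deg X\le D$ satisfies
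\[
\h_f(X)\ge c\,h^+(f).
\]
\end{theorem}

No genericity is asked of $X$, which may depend on $f$ in any way. When $X$ is the critical hypersurface, the inequality was proved up to an additive constant by Gauthier--Taflin--Vigny \cite[Theorem A]{GTV26}, for all $N,d\ge 2$. Their method, extended to other families of subvarieties by Gauthier--Taflin \cite{GT26}, produces a non-zero bifurcation measure by means of blenders.

Our argument is algebraic. We have to show that the canonical height of any family of subvarieties dominating the moduli space has positive arithmetic self-intersection. We study it near the boundary divisor $t=0$ of the family
\[
f(x)=q(x)\cdot gx+t\,Q(x),
\]
where $g$ is linear and $q$ is a form of degree $d-1$; in dimension one, iteration at such boundary points was analyzed by DeMarco \cite{DeM05}. As $t\to0$, the iterates of a subvariety break up into a growing collection of ruled varieties, which are moved around by the powers of $g$. These powers are dense in a torus. This allows us to use the toric Bogomolov theorem, together with the quantitative fundamental inequality, to prove positivity on the boundary divisor. To pass to the interior we compare two rates. The set of points which follow $g$ for $k$ steps has mass about $d^{-rk}$ on the iterates of an $r$-dimensional subvariety, and mass at most $d^{-Nk}$ in $\bP^N$. If the self-intersection vanished, this would contradict the variational principle of Szpiro--Ullmo--Zhang \cite{SUZ97} and Yuan \cite{Yua08}.

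\subsection{Application 1: Uniformity in the dynamical Bogomolov conjecture}
As anticipated in \cite[\S1.3]{MY25}, a gap principle in every dimension bounds the number of small points.

\begin{theorem}\label{bogomolov}
For every $D\ge1$ there are a dense Zariski open set $U\subset\End$, defined over $\bQ$, and constants $\varepsilon,B>0$ depending only on $N,d,D$, with the following property. Let $K$ be $\bQ$ or a function field of characteristic zero and let $f\in U(\Kbar)$. Then for every proper subvariety $X\subsetneq\bP^N_{\Kbar}$ of degree at most $D$,
\[
\#\{x\in X(\Kbar):\ \h_f(x)<\varepsilon\,h^+(f)\}\le B.
\]
\end{theorem}

\subsection{Application 2: Preperiodic points of complex endomorphisms}
Write $\Prep(f)$ for the set of preperiodic points of $f$.

\begin{corollary}\label{mm}
With $U$ and $B$ as in Theorem \ref{bogomolov}, we have $\#(X\cap\Prep(f))\le B$ for every $f\in U(\bC)$ and every hypersurface $X\subset\bP^N_\bC$ of degree at most $D$.
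\end{corollary}

The closest earlier results are in \cite{GT26}. For general regular \emph{polynomial} endomorphisms, Gauthier and Taflin bound the number of preperiodic points of $X$ lying outside an exceptional hypersurface \cite[Theorem D]{GT26}. They note that uniform bounds for general endomorphisms of projective space are beyond their methods. They also prove, for $N=2$ and with the help of a different degeneration, a conjecture of DeMarco--Mavraki \cite[Conjecture 4.1]{DM24}: maps with a special subvariety of bounded degree and intermediate dimension are not Zariski dense \cite[Theorem C]{GT26}. Special subvarieties contain a dense set of preperiodic points, so Corollary \ref{mm} implies this conjecture for $N=2$ and, when $d>N$, in every dimension.

\begin{example}
For each $d\ge2$ there is $B$ such that a general degree $d$ endomorphism of $\bP^2_\bC$ has at most $B$ preperiodic points on any line, and at most $B$ preperiodic points on its critical curve. For polynomial maps, the analogue of the second statement is \cite[Theorem D]{GTV26}.
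\end{example}

\subsection{Further questions}
We do not settle \cite[Question 1.9]{MY25} in full. Our open set depends on $D$, we do not identify its complement, and our constants are not explicit. The restriction on the degree enters through Lemmas \ref{generic} and \ref{hyperbolic}.

\begin{question}
Does Theorem \ref{gap} hold when $N\ge3$ and $2\le d\le N$? Can $U$ be chosen independently of $D$?
\end{question}

\subsection{Structure of the article}
In \S\ref{sec:heights} we collect what we need about heights. The geometry of the degeneration is the subject of \S\ref{sec:degeneration}. We prove a height gap on the boundary in \S\ref{sec:boundary} and transfer it to the interior in \S\ref{sec:interior}. The results above are deduced in \S\ref{sec:proofs}.

\section{Heights}\label{sec:heights}

\subsection{Heights of varieties}
Let $h$ be the Weil height defined by maximum norms; over function fields we use the conventions of \cite[\S2]{MY25}. Let $\Ch(Z)$ be the Chow form of an effective $r$-cycle $Z$ in $\bP^N$. The canonical height $\h_f(Z)$ is characterized by
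\begin{equation}\label{tate}
\Bigl|\deg Z\cdot\h_f(Z)-\frac{h(\Ch(f^m_*Z))}{d^{m(r+1)}}\Bigr|\le \frac{C(N,d)}{d^m}\,\deg Z\cdot(h(f)+h(2))\qquad(m\ge0);
\end{equation}
see \cite[\S4.1]{MY25}. Over $\Qbar$ we also write $h(Z)=\overline{O(1)}^{\,r+1}\cdot Z$, where $\overline{O(1)}$ is the nef adelic line bundle inducing $h$. This is additive and non-negative, and it differs from $h(\Ch(Z))$ by $O(\deg Z)$. By Zhang's inequality \cite[Theorem 1.10]{Zha95}, if $X$ is irreducible and $h\ge a$ on a dense open subset of $X$, then $h(X)\ge a\deg X$.

The degree of a closed set is the sum of the degrees of its components. We use the quantitative fundamental inequality in the following form.

\begin{theorem}[{\cite[Theorem 1.1]{MY25}}]\label{MY}
Let $f$ be an endomorphism of $\bP^k_{\Kbar}$ of degree at least $2$ and let $X$ be an irreducible subvariety of dimension $r\ge1$, with $\h_f(X)>0$ and $h(f)+h(2)\le A\,\h_f(X)$. Then the points of $X$ with $\h_f(x)<c(r)\h_f(X)$ lie in a proper closed subset of $X$ whose degree is bounded in terms of $k,\deg f,\deg X$ and $A$. Here $c(r)>0$ depends only on $r$.
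\end{theorem}

For Theorem \ref{gap} we need this only for the squaring map over $\Qbar$, for which $\h_f(X)=h(X)/\deg X$. That case goes back to David--Philippon \cite{DP99}, who also prove the following uniform toric Bogomolov theorem. Let $\bT\subset\bP^N$ be the standard torus, identified with the group of matrices $\mathrm{diag}(1,*,\dots,*)$.

\begin{theorem}[\cite{DP99}]\label{toric}
Let $W\subset\bP^N_{\Qbar}$ be irreducible. If $W\cap\bT$ is non-empty and is not a coset of a subtorus, then $h(W)\ge c(N,\deg W)>0$.
\end{theorem}

\subsection{Intersection numbers of heights}\label{sec:intersection}
Let $V$ be an irreducible variety of dimension $n$ over $\Qbar$. Unless we say otherwise, \emph{an inequality between functions on $V(\Qbar)$ is meant to hold on some dense Zariski open subset.} A \emph{model height} on $V$ is the height function of a nef adelic $\bQ$-line bundle on a projective variety birational to $V$. Non-negative constants are model heights, as is $h\circ\phi$ for any rational map $\phi$ to a projective space. A \emph{nef height} is a function $u$ such that $|u-u_i|\le\eta_iH$ for some model heights $u_i,H$ and some $\eta_i\to0$.

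Model heights have symmetric, multilinear, non-negative intersection numbers $(u_0\cdots u_n)_V$, normalized to be independent of the field of definition. They have the following properties.

\begin{enumerate}
\item[(P1)] \emph{Monotonicity.} If $u$ is a difference of model heights and $u\ge0$, then $(u\,u_1\cdots u_n)_V\ge0$. Indeed, by a theorem of Qu--Yin \cite{QY}, an adelic line bundle with non-negative essential minimum is pseudo-effective. Thus intersection numbers depend only on the height functions. They extend by continuity to nef heights, for which (P1) still holds.

\item[(P2)] \emph{Projection formula.} Let $V\to S$ be dominant of relative dimension $k$. For model heights $u_0,\dots,u_k$ on $V$, the function $\langle u_0,\dots,u_k\rangle\colon s\mapsto(u_0\cdots u_k)_{V_s}$ is a model height on $S$. For nef heights $w_i$ on $S$,
\[
(u_0\cdots u_k\,w_1\cdots w_{n-k})_V=(\langle u_0,\dots,u_k\rangle\, w_1\cdots w_{n-k})_S .
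\]
If $u_0$ comes from $S$, then $\langle u_0,\dots,u_k\rangle$ is $u_0$ times the geometric intersection number of $u_1,\dots,u_k$ on the generic fiber. This is the theory of the Deligne pairing, applied to a flat model; see \cite[Chapter 4]{YZ}.

\item[(P3)] \emph{Yuan's bigness theorem} (\cite[Theorem 2.2]{Yua08}, \cite[Theorem 5.2.2]{YZ}). If $u,u'$ are model heights and $(u^{n+1})_V>(n+1)(u^nu')_V$, then a multiple of the difference of their line bundles has a non-zero section of norm at most $1$ everywhere. In particular $u\ge u'$. By continuity this last conclusion also holds for nef heights.

\item[(P4)] \emph{Restriction to divisors.} Let $\varphi$ be a non-negative expression built from finitely many terms $\log|F|$, with $F\in\Qbar(V)^\times$, by sums, differences, maxima and minima. Its normalized sum $[\varphi]$ over all places is a difference of model heights, and it is the height attached to an effective adelic divisor. The multiplicity $\ord_Y\varphi$ of this divisor along a prime divisor $Y$ of a normal model is obtained by replacing each $\log|F|$ with $-\ord_YF$. For $u_i=h\circ\phi_i$, the induction formula \cite{CLT09} gives
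\[
([\varphi]\,u_1\cdots u_n)_V\ge\sum_Y\ord_Y(\varphi)\,(u_1\cdots u_n)_Y .
\]
\end{enumerate}

\section{A degeneration to linear maps}\label{sec:degeneration}

In this section we describe the limits of the iterates of a subvariety when the endomorphism degenerates to a linear map. The main result, Corollary \ref{visible}, says that these limits determine all the parameters.

\subsection{The parameter space}
Let $\sS_k$ be the space of forms of degree $k$ in $x_0,\dots,x_N$, and $\Mat$ the space of square matrices of size $N+1$. To a triple $b=(q,g,Q)\in\sS_{d-1}\times\Mat\times\sS_d^{N+1}$ and a scalar $t$ we attach
\[
f_{b,t}(x)=q(x)\cdot gx+t\,Q(x).
\]
Let $\cB_0$ be the set of pairs $(q,g)$ such that $g\in\bT$ and each $x_i^{d-1}$ has coefficient $1$ in $q$. The subspace $\Theta(q,g)=\sS_{d-1}\cdot g+q\cdot\Mat$ of $\sS_d^{N+1}$ has constant dimension on $\cB_0$. Fix a point of $\cB_0(\bQ)$ at which $g$ has distinct eigenvalues, a complement $\cQ$ of $\Theta$ at that point, and a non-zero linear form $\nu$ on $\cQ$. Put
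\[
\cB=\cB_0\times\{Q\in\cQ:\nu(Q)=1\}.
\]
At the chosen point, conjugation, scaling and motion in $\cB_0$ move the product $q\cdot g$ in all directions of $\Theta$. Hence \emph{the conjugates of the maps $f_{b,t}$, with $(b,t)\in\cB\times\bA^1$, contain a dense open subset of $\End$.}

For the rest of this section $b=(q,g,Q)$ is the generic point of $\cB$. Let $\Gamma=\{q=0\}$, and for $x\in\Gamma$ let $\Lambda_x$ be the span of $gx$ and $Q(x)$. It does not change if we replace $Q$ by $Q^\sharp=cQ+a\cdot g+q\cdot g'$, where the scalar $c$ and the coefficients of $a\in\sS_{d-1}$ and $g'\in\Mat$ are new indeterminates. The coefficients of $Q^\sharp$ are algebraically independent over $\kappa_0=\overline{\bQ(q,g)}$. In particular:
\begin{equation}\label{G}
\text{for $x\in\Gamma(\kappa_0)$, the line $\Lambda_x$ is generic over $\kappa_0$ among the lines through $gx$.}
\end{equation}
If we also change coordinates and rescale $q$ and $g$ generically, all the coefficients of the triple become algebraically independent. We call such a triple \emph{fully generic}. If $(q,g,Q)$ is fully generic, so is $(q,g^{j+1},g^jQ)$ for each $j\ge0$.

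\begin{lemma}\label{generic}
The hypersurface $\Gamma$ is smooth and contains no $\bT$-orbit. Moreover:
\begin{enumerate}
\item For every $x\in\Gamma$ the span $\Lambda_x$ is a line, and $g^j\Lambda_x\not\subset\Gamma$ for all $j\ge0$.
\item Every infinite set of powers of $g$ is Zariski dense in $\bT$. So for a point $y$ over any extension field, $g^jy\in\Gamma$ for only finitely many $j$.
\item Given $a$ and $k_0$ there is $k_1$ such that any set of at most $a$ points is disjoint from $g^{-k}\Gamma$ for some $k\in[k_0,k_1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $q$ is generic up to coordinates, so $\Gamma$ is smooth. The closure of a $\bT$-orbit contains a coordinate point, and $\Gamma$ contains none. For (1) we may take the triple fully generic and $j=0$. For fixed $x$, the dependence of $gx$ and $Q(x)$ is a condition of codimension $N$ on $(g,Q)$. The inclusion $\Lambda_x\subset\Gamma$ has codimension at least $d\ge N$, because the lines in $\Gamma$ do so in the Grassmannian. Since $\dim\Gamma=N-1$, neither occurs. For (2), choose a real valuation whose values on the $N$ non-trivial eigenvalues of $g$ are linearly independent over $\bQ$. The monomials of a given Laurent polynomial then have distinct valuations at $g^j$ when $|j|$ is large. Part (3) follows from (2) and the noetherianity of $(\bP^N)^a$.
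\end{proof}

Let $P=\{(x,y):x\in\Gamma,\ y\in\Lambda_x\}$, with projections $\pi\colon P\to\Gamma$ and $\rho\colon P\to\bP^N$. Put $L=\pi^*O(1)$ and $\xi=\rho^*O(1)$. Writing $y=\alpha\,gx+\beta\,Q(x)$ defines sections $\alpha$ of $\xi-L$ and $\beta$ of $\xi-dL$ without common zeros. Thus $P$ is the restriction to $\Gamma$ of the fixed bundle $\mathbf P=\bP(O(-1)\oplus O(-d))$ of lines over $\bP^N$. The class $\xi$ is ample, so $\rho$ is finite, and $\xi-L$ is nef. The relation $(\xi-L)(\xi-dL)=0$ gives
\begin{equation}\label{relation}
\xi^k=a_k\,\xi L^{k-1}-d\,a_{k-1}L^k,\qquad a_k=\frac{d^k-1}{d-1}.
\end{equation}
By Lemma \ref{generic}, the divisor $\Gamma_j=\{(x,y)\in P:g^jy\in\Gamma\}$ is finite and flat of degree $d-1$ over $\Gamma$.

Fix $r$ with $0<r<N$. For an $(r-1)$-cycle $V$ on $\Gamma$, and an $r$-cycle $W$ on $\bP^N$ with no component in $\Gamma$, we set
\[
J(V)=\rho_*\pi^*V,\qquad \Psi_jV=g^jJ(V)\cdot\Gamma,\qquad \Phi W=gW+J(W\cdot\Gamma).
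\]
By \eqref{relation}, $\deg J(V)=a_r\deg V$ and $\deg\Phi W=d^r\deg W$. By Lemma \ref{generic}, $\Phi^\ell J(V)$ is defined for all $\ell$.

The next lemma adapts the method of Clemens, Ein and Voisin \cite{Cle86,Ein88,Voi96}.

\begin{lemma}\label{hyperbolic}
Assume $d>N$. Let $\mathcal C$ be a smooth projective curve of genus $\gamma$ over an algebraically closed extension field. For any non-constant morphism $\mathcal C\to\Gamma_j$ along which $\beta\not\equiv0$, we have $\deg_{\mathcal C}L\le2\gamma-2$.
\end{lemma}

\begin{proof}
We may assume that the triple is fully generic and that $j=0$. Passing to $Q^\sharp$ also ensures that $\alpha\not\equiv0$ on $\mathcal C$. Let $\mathbf V$ be the vector space of all triples and let $\mathcal G\subset\mathbf V\times\mathbf P$ be the universal variety $\Gamma_0$. The map $(g,Q)\mapsto y$ is a submersion, so by generic smoothness $\mathcal G\to\mathbf V$ is smooth over our triple. By adjunction
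\[
K_{\Gamma_0}=(d-3)\xi+(2d-N-1)L.
\]
Let $\mathcal N$ and $\mathcal E$ be the quotients of $T\Gamma_0|_{\mathcal C}$ and $T\mathcal G|_{\mathcal C}$ by the saturation of $T\mathcal C$. Then $\mathcal N$ has rank $N-2$ and degree at most $2\gamma-2-\deg_{\mathcal C}K_{\Gamma_0}$, and $\mathcal E/\mathcal N=\mathbf V\otimes O_{\mathcal C}$.

Since the triple is fully generic, the morphism from $\mathcal C$ deforms with it, so every vector of $\mathbf V$ lifts to a section of $\mathcal E$. The infinitesimal action embeds $\mathfrak{sl}_{N+1}$ in $\mathbf V$, and on this subspace we choose the lifts given by the action on $\mathcal G$. The resulting splitting gives a surjection $T\mathcal G|_{\mathcal C}\to\mathcal N$ which kills the vector fields of $\mathfrak{sl}_{N+1}$. As $\deg_{\mathcal C}\xi\ge d\deg_{\mathcal C}L>0$, we have $x\neq y$ generically on $\mathcal C$, and $\mathrm{SL}_{N+1}$ is transitive on pairs of distinct points. So the sheaf $\mathcal K\subset T\mathcal G|_{\mathcal C}$ of vectors fixing $x$ and $y$ maps generically onto $\mathcal N$.

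At a general point, $\mathcal K$ consists of the $(\dot q,\dot g,\dot Q,\dot\alpha)$ such that $\dot q(x)=\dot q(y)=0$ and $\dot\alpha\,gx+\alpha\,\dot gx+\beta\,\dot Q(x)$ is proportional to $y$. Let $X_i$ be the coordinate forms, and let $\lambda_x$ stand for any of the forms $x_iX_k-x_kX_i$. Then $\mathcal K$ is generically spanned by the vectors
\begin{gather*}
\dot q\in\lambda_x\lambda_y\sS_{d-3},\qquad(\dot g,\dot\alpha)=(g,-\alpha),\qquad\dot g=yX_i,\qquad \dot g=e\lambda_x,\\
(\dot g,\dot Q)=(-\beta F(x)X_i,\ \alpha x_iF),
\end{gather*}
where $e$ is a constant vector, $F\in\sS_d^{N+1}$, and the unlisted entries vanish. These are sections of $\mathcal K$ twisted by $L+\xi$, $0$, $\xi$, $L$ and $\xi$ respectively. Hence $\mathcal N(L+\xi)$ is generically generated by global sections and has non-negative degree. We obtain
\[
2\gamma-2\ge(d-N-1)\deg_{\mathcal C}\xi+(2d-2N+1)\deg_{\mathcal C}L\ge\deg_{\mathcal C}L.\qedhere
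\]
\end{proof}

\subsection{Limits of iterated subvarieties}\label{sec:family}
\textbf{From now until the end of \S\ref{sec:interior} we fix the following family.} Let $\mathrm{Chow}$ be a Chow variety of $r$-cycles in $\bP^N$. Let $S\subset\cB\times\bA^1\times\mathrm{Chow}$ be an irreducible locally closed subvariety over $\Qbar$ which dominates $\cB\times\bA^1$. We assume that for each $s=(b,t,Z_s)\in S$ the map $f_s=f_{b,t}$ lies in $\End$ and $Z_s$ is an irreducible subvariety. Put $n=\dim S$.

Let $\overline S$ be the normalization of the closure of $S$, and let $E\subset\overline S$ be a component of $\{t=0\}$ which dominates $\cB$. Let $\kappa$ be the algebraic closure of $\Qbar(E)$. We embed the local ring of $\overline S$ at $E$ in $O=\kappa[[\varpi]]$, in such a way that $\varpi$ is a uniformizer of both rings and $q,g,Q$ have constant coefficients.

Let $(f,Z)$ be the generic member of the family. Let $\cZ_m\subset(\bP^N_O)^{m+1}$ be the closure of $\{(z,f(z),\dots,f^m(z)):z\in Z\}$, with projections $\phi_0,\dots,\phi_m$, and let $\fz_m$ be its special fiber, viewed as an $r$-cycle. The coordinates of $f$ generate the ideal sheaf $(q,t)$, so $\cZ_{m+1}\to\cZ_m$ is the blow-up of $(q\circ\phi_m,t)$. The closure of the graph of $f$ has special fiber $\mathrm{graph}(g)\cup P$, which is finite over the second factor. Hence $\phi_m$ is finite on $\cZ_m$. We measure degrees on $\cZ_m$ by means of $\phi_m$. The cycle
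\[
\Zbar_m=\phi_{m*}\fz_m
\]
is the specialization of $f^m_*Z$.

\begin{definition}
A component $Y$ of $\fz_m$ is \emph{trapped} if $g^j\phi_m(Y)\subset\Gamma$ for some $j\ge0$. An irreducible $(r-1)$-dimensional subvariety $A$ of $\fz_m$ is \emph{free} if $\phi_m(A)\subset\Gamma$ and $A$ lies in no trapped component.
\end{definition}

If $Y$ is not trapped, the only component of $\fz_{m+1}$ mapping onto it is its strict transform. This is isomorphic to $Y$, satisfies $\phi_{m+1}=g\phi_m$, and is not trapped. A component of $\fz_{m+1}$ which is contracted in $\cZ_m$ has the form $P_A=A\times_\Gamma P$ with $\dim A=r-1$, and it is not trapped by Lemma \ref{generic}(1). Therefore \emph{trapped components map onto trapped components}.

\begin{lemma}\label{escape}
Some $\fz_m$ has a component which is not trapped. If $d>N$, then $\fz_m$ has no trapped component for large $m$.
\end{lemma}

\begin{proof}
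Suppose that every $\fz_m$ has a trapped component. We can then choose trapped components $Y_m$ with $Y_{m+1}$ mapping onto $Y_m$. The special fiber of the normalization $\cZ'$ of $\cZ_0$ has finitely many components, so one of them, $Y'$, dominates every $Y_m$. We obtain points $x^{(m)}\in\bP^N(\kappa(Y'))$. For each $m$, either $x^{(m+1)}=gx^{(m)}$, or $(x^{(m)},x^{(m+1)})$ is a point of $P$ with $\beta\ne0$. Call $m$ a \emph{jump} in the second case. There are infinitely many jumps, by Lemma \ref{generic}(2). If $m$ and $m+1+j$ are consecutive jumps, then $(x^{(m)},x^{(m+1)})\in\Gamma_j$.

Suppose $d>N$. View $\kappa(Y')$ as the function field of a curve over a subfield over which $x^{(0)}$ is transcendental. The degree of $x^{(m)}$ on this curve never decreases, and it is multiplied by at least $d$ at each jump. This contradicts Lemma \ref{hyperbolic}.

It remains to treat $N=d=2$ and to exclude that all components of all $\fz_m$ are trapped. In that case no component is ever contracted, so $\cZ_m\to\cZ_0$ is finite and every $\phi_m$ is a morphism on $\cZ'$. At a jump, $\alpha/\beta$ is the restriction to $Y'$ of $q(\phi_m)/t$, whose poles lie on the other components of the special fiber. So $\beta$ vanishes only on a fixed finite subset of the normalization of $Y'$.

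On the other hand $\Gamma$ is a line, $\pi\colon\Gamma_j\to\Gamma$ is an isomorphism, and $\psi_j=g^j\rho\,\pi^{-1}$ is a self-map of $\Gamma$. For $q=x_0$ and $j=0$ it is given by the forms $Q_0\cdot(gx)_i-(gx)_0\cdot Q_i$, $i=1,2$, and every pair of binary cubics has this shape. So each $\psi_j$ is a generic cubic map, and every point has at least two preimages under it. Moreover $\beta$ has a zero on $\Gamma_j$, because $\xi-2L$ has degree $1$ there. If $m$ is the $(k+1)$-st jump, $x^{(m)}$ factors through a composition of $k$ maps $\psi_j$. Hence $\beta$ has at least $2^k$ distinct zeros, a contradiction.
\end{proof}

Let $A\subset\fz_m$ be free. Then $q\circ\phi_m$ and $t$ form a system of parameters of the two-dimensional local ring of $\cZ_m$ at $A$. The fiber of the blow-up over the generic point of $A$ is therefore a whole projective line, so $P_A$ is a component of $\fz_{m+1}$. Its multiplicity in $\mathrm{div}(t)$ is the Samuel multiplicity of this system of parameters \cite[\S4.3]{Ful98}, namely $\sum_Y\ord_Y(t)\ord_A(q\circ\phi_m|_Y)$. In other words, \emph{the coefficient of $P_A$ in $\fz_{m+1}$ equals the coefficient of $A$ in $\phi_m^*\Gamma\cdot\fz_m$.}

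Call an effective cycle $\fc\le\fz_m$ \emph{admissible} if each of its components is $P_A$, or an iterated strict transform of $P_A$, for some free $A$. On such a component the divisor $\phi_m^*\Gamma$ is finite and flat over $A$. Its components map onto $A$, so they are again free. Let $\Phi\fc$ be the sum of the strict transform of $\fc$ and of $P_{\phi_m^*\Gamma\cdot\fc}$, where $A\mapsto P_A$ is extended linearly. We have shown that
\begin{equation}\label{admissible}
\text{$\Phi\fc\le\fz_{m+1}$ is admissible,}\qquad\phi_{m+1*}\Phi\fc=\Phi(\phi_{m*}\fc),\qquad\deg\Phi\fc=d^r\deg\fc.
\end{equation}
Let $\cV$ be the set of all varieties $\phi_m(A)$, for $m\ge0$ and $A\subset\fz_m$ free. It has two properties.
\begin{enumerate}
\item[(V1)] Let $V\in\cV$. All components of all $\Psi_jV$ lie in $\cV$, and there is $m_V$ such that $\Phi^\ell J(V)\le\Zbar_{m_V+\ell}$ for every $\ell\ge0$.
\item[(V2)] Let $Y$ be a component of $\fz_m$ which is not trapped, and $W=\phi_m(Y)$. There is a dense open $W^*\subset W$ such that, for all $j\ge0$, every component of $g^jW\cap\Gamma$ meeting $g^jW^*$ lies in $\cV$.
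\end{enumerate}
The first follows from \eqref{admissible}. For the second, remove from $W$ the image of the intersection of $Y$ with the trapped components.

\subsection{Recovering the parameters}
Let $\cW$ be the set of those supports $|J(V)|$, $V\in\cV$, which meet $\bT$.

Let $W\subset\bP^N_\kappa$ be irreducible of dimension $r$. Let $\Pi$ be the $\bT$-orbit containing its generic point, and put $W^\circ=W\cap\Pi$. Since $\Gamma$ contains no $\bT$-orbit, for general $\tau\in\bT$ the set $\tau W\cap\Gamma$ has dimension $r-1$ and $\tau(W\setminus W^\circ)\cap\Gamma$ has smaller dimension. Thus
\begin{equation}\label{dominant}
\{(\tau,w)\in\bT\times W^\circ:\tau w\in\Gamma\}\ \text{ dominates }\bT.
\end{equation}
The map $(\tau,w)\mapsto(w,\tau w)$ makes this variety a torus bundle over $W^\circ\times(\Gamma\cap\Pi)$. As the powers of $g$ are dense in $\bT$, there is a component $\Sigma$ of $\Gamma\cap\Pi$ such that
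\begin{equation}\label{dense}
\text{the pairs of the form $(w,g^jw)$, $j\ge0$, are Zariski dense in $W\times\Sigma$.}
\end{equation}
If $W$ meets $\bT$, then $\Sigma$ is dense in $\Gamma$.

\begin{lemma}\label{many}
If $Y$ is a component of $\fz_m$ which is not trapped, then $\phi_m(Y)$ contains a dense union of varieties $g^{-j}V$ with $V\in\cV$ and $|J(V)|\in\cW$. Moreover, some member of $\cW$ contains a line which meets the coordinate hyperplanes in $N+1$ distinct points.
\end{lemma}

\begin{proof}
By \eqref{G}, $\Lambda_x$ meets $\bT$ for general $x\in\Sigma$. So the first claim follows from \eqref{dense} and (V2). By Lemma \ref{escape}, $\cW$ is then non-empty. Applying \eqref{dense} to one of its members, we see that $\bigcup\cV$ is dense in $\Gamma$. The second claim now follows from \eqref{G}.
\end{proof}

\begin{proposition}\label{rigidity}
Let $\Omega\supset\kappa$ be algebraically closed and let $\sigma\in\bT(\Omega)$. Let $\Omega_0\subset\Omega$ be an algebraically closed subfield over which $g$ and all $\sigma W$, $W\in\cW$, are defined. Then $\kappa(\sigma)\subset\Omega_0$.
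\end{proposition}

\begin{proof}
We write $\widehat T$ for tangent spaces to affine cones, and multiply vectors coordinatewise. For $W\in\cW$, let $\fs_W$ be the space of $\theta\in\Omega^{N+1}$ with $\theta w\in\widehat T_wW$ for general $w\in W$. It is the Lie algebra of the stabilizer in $\mathbb G_m^{N+1}$ of the cone over $W$. So it is a proper subspace, defined over $\bQ$, which contains the scalars. Let $F$ be a homogeneous rational map from the cone over $\Gamma$ to $\Omega^{N+1}$. For $x=g^jw$, the condition
\begin{equation}\label{tangent}
F(x)\in\widehat T_x(g^jW)
\end{equation}
reads $x^{-1}F(x)\in w^{-1}\widehat T_wW$. Therefore \emph{either $x^{-1}F(x)\in\fs_W$ for general $x$, or \eqref{tangent} fails for all pairs $(w,g^jw)$ in a dense open subset of $W\times\Gamma$.}

\emph{Step 1: $\sigma$ and $q$ are defined over $\Omega_0$.} By \eqref{G}, the second alternative holds for $F=g^{-1}Q$. So for a dense set of pairs $(w,x=g^jw)$, the line $\Lambda_x$ meets $\bT$ and is not contained in $g^{j+1}W$. Let $V\in\cV$ be a component of $g^jW\cap\Gamma$ through $x$, and let $W'=|J(V)|\in\cW$. Then $W'\neq g^{j+1}W$, so $gV$ is a component of $g^{j+1}W\cap W'$. Hence $\sigma V$ is defined over $\Omega_0$. These $V$ are dense in $\Gamma$, so $\sigma\Gamma$ is defined over $\Omega_0$. The coefficient of $x_i^{d-1}$ in its equation $q(\sigma^{-1}x)$ is $\sigma_i^{1-d}$, and $\sigma_0=1$. The claim follows.

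Step 1 applies in particular with $\Omega_0=\kappa$ to any $\sigma$ which stabilizes all members of $\cW$. So their common stabilizer is finite, and $\bigcap_W\fs_W$ consists of the scalars.

\emph{Step 2: $Q$ is defined over $\Omega_0$.} Let $\partial$ be a derivation of $\Omega$ over $\Omega_0$; we must show that $\partial Q=0$. By \eqref{G}, $g^{-1}Q(x)\notin\widehat T_x\Gamma$ for general $x$. So there is a unique rational function $c$ on $\Gamma$ such that $F=g^{-1}(\partial Q-cQ)$ is tangent to the cone over $\Gamma$.

Take $W,j,V,W'$ as in Step 1; all these varieties are defined over $\Omega_0$. If $x'$ is an $\Omega_0$-point of the cone over $V$ and $u\in\Omega_0$, then $y=gx'+uQ(x')$ lies on the cone over $W'$. Hence $\partial y=u(\partial Q)(x')$ is tangent to that cone. For general $(x',u)$ the tangent space is spanned by $Q(x')$ and $(g+u\,dQ_{x'})\widehat T_{x'}V$. Thus
\[
(\partial Q)(x')\wedge Q(x')\wedge\textstyle\bigwedge^r(g+u\,dQ_{x'})\widehat T_{x'}V=0
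\]
for all $u$ and all smooth points $x'$ of $V$. By \eqref{dominant} and generic smoothness, we may assume that $g^jW$ is smooth and transverse to $\Gamma$ at $x$. Also $Q(x)\notin g\widehat T_x\Gamma$. Setting $u=0$ and $x'=x$ gives $F(x)\in\widehat T_xV$, so \eqref{tangent} holds for a dense set of pairs. It follows that $x^{-1}F(x)\in\fs_W$ for every $W$, that is, $F(x)$ is proportional to $x$.

So $\partial Q$ is a combination of $gx$ and $Q(x)$ on $\Gamma$. These vectors are everywhere independent, so the coefficients are a form of degree $d-1$ and a constant $c$. Hence $\partial Q-cQ\in\Theta(q,g)\cap\cQ=0$. Applying $\nu$ gives $c=0$.

\emph{Step 3: $\Zbar_0$ is defined over $\Omega_0$.} If $|J(V)|\in\cW$, then $\pi^{-1}V$ is a component of $\rho^{-1}|J(V)|$, so $V$ is defined over $\Omega_0$. By Lemma \ref{many}, so is the image of each component which is not trapped. If $N=2$, the images of trapped components are among the curves $g^{-j}\Gamma$. By Lemma \ref{escape}, $\Zbar_m$ is therefore defined over $\Omega_0$ for large $m$ in all cases. Now each component of $\Zbar_m$ is $\phi_m(Y)$ for a component $Y$ of $\fz_{m+1}$. The variety $(\phi_m,\phi_{m+1})(Y)$ is a component of the preimage of $\phi_{m+1}(Y)$ under the finite map $\mathrm{graph}(g)\cup P\to\bP^N$. The claim follows by descending induction on $m$.

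Finally, $\kappa$ is algebraic over the field generated by $b$ and the Chow point of $\Zbar_0$.
\end{proof}

\begin{corollary}\label{visible}
There are $W_1,\dots,W_p\in\cW$, an irreducible quasi-projective variety $E'$ which is quasi-finite and dominant over $E$ and over which the $W_i$ are defined, and a constant $c_1>0$, with the following property. Put $H=1+h$ on $E'$. For all $e\in E'(\Qbar)$ and all $\sigma\in\bT(\Qbar)$,
\[
h(\sigma W_{1,e})\ge c_1\qquad\text{and}\qquad h(g_e)+\sum_{i=1}^ph(\sigma W_{i,e})\ge c_1\bigl(H(e)+h(\sigma)\bigr).
\]
\end{corollary}

\begin{proof}
Let $W_1$ contain a line as in Lemma \ref{many}. No non-trivial character is constant on such a line. So the general specialization of $W_1$ is not a coset, and Theorem \ref{toric} gives the first inequality. Apply Proposition \ref{rigidity} with $\sigma$ generic. It provides $W_2,\dots,W_p$ such that the map
\[
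(e,\sigma)\longmapsto\bigl(g_e,\Ch(\sigma W_{1,e}),\dots,\Ch(\sigma W_{p,e})\bigr)
\]
is generically finite. Being $\bT$-equivariant, it is quasi-finite on $E'\times\bT$ once we shrink $E'$. For a quasi-finite morphism, the height of a point is bounded by an affine function of the height of its image. The first inequality absorbs the additive constant.
\end{proof}

\section{A height gap on the boundary}\label{sec:boundary}

On $S$, consider
\[
M(s)=\deg Z\cdot\h_{f_s}(Z_s),\qquad M_m(s)=d^{-m(r+1)}h(\Ch(f^m_{s*}Z_s)).
\]
By \eqref{tate}, $M$ is a nef height, approximated by the model heights $M_m$. The restriction of $M_m$ to $E$ is $M_m^E(e)=d^{-m(r+1)}h(\Ch(\Zbar_{m,e}))$. Our aim in this section is the following.

\begin{theorem}\label{boundary}
There is $c>0$ such that $M_m^E\ge cH$ on $E'$ for all large $m$. In particular, by \textup{(P1)},
\[
\omega:=\liminf_{m\to\infty}\bigl((M_m^E)^n\bigr)_E>0.
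\]
\end{theorem}

The idea is that $M^E_m$ bounds the height of each member of $\cV$ up to a fixed multiple of $H$, whereas some members of $\cV$ have much larger height. We keep the notation $\Gamma,J,\Psi_j,\Phi$ for specializations at $b\in\cB(\Qbar)$.

\subsection{Growth of heights}

\begin{lemma}\label{growth}
There is a constant $C_0$ such that, for each $\ell\ge0$, each $b$ in a dense open subset of $\cB$ depending on $\ell$, and each effective $(r-1)$-cycle $V$ on $\Gamma$,
\[
h(\Phi^\ell J(V))\ge d^{(r+1)\ell}\bigl(h(V)-C_0(1+h(b))\deg V\bigr).
\]
\end{lemma}

\begin{proof}
We take $b$ such that Lemma \ref{generic}(1) holds for $j\le\ell$. Let $\epsilon_j$ denote quantities of the form $C(j+1)(1+h(b))$, with $C$ independent of $j,\ell,b,V$. We first show that
\begin{equation}\label{onestep}
h(g^jJ(V))\ge h(V)-\epsilon_j\deg V,\qquad h(\Psi_jV)\ge(d^{r+1}-1)h(V)-\epsilon_j\deg V.
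\end{equation}
On $\mathbf P$, let $w=h(x)$, and let $u\ge w$ be the height for $\xi$ defined by the monomials $\alpha x_i$ and $\beta x_i^d$. The coordinates of $g^jy$ have no common zero on $P$. By the effective Nullstellensatz, $h(g^jy)\ge u-\epsilon_j$ at every point of $P$. Since $(u^{r+1})_{\pi^*V}\ge(uw^r)_{\pi^*V}=h(V)$, we get the first inequality.

For the second, let $V'=\Gamma_j\cdot\pi^*V$, so that $h(\Psi_jV)\ge(u^r)_{V'}-\epsilon_j\deg V$. The divisors $\alpha=0$ and $\beta=0$ of $\mathbf P$ are disjoint over $\mathbb Z$, and they have smooth Green functions with disjoint supports. For the corresponding metrics, \eqref{relation} holds in the arithmetic Chow ring. Changing metrics on the fixed variety $\mathbf P$ changes heights of cycles by a bounded multiple of their degree \cite[\S3.2]{BGS94}. Hence
\begin{equation}\label{arithrel}
(u^r)_{V'}=a_r(uw^{r-1})_{V'}-d\,a_{r-1}(d-1)h(V)+O(\deg V).
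\end{equation}
Write $q(g^jy)=\sum_ic_i(x)\alpha^i\beta^{d-1-i}$. The forms $c_i(x)x_k^{(d-1)i}$ all have degree $d(d-1)$ and have no common zero on $\Gamma$. By the lemmas of Gauss and Gelfond and by the Nullstellensatz, the sum of $u$ over the fiber of $\Gamma_j$ above any $x\in\Gamma$ is
\[
(d-1)h(x)+h\bigl([c_i(x)x_k^{(d-1)i}]_{i,k}\bigr)+O(1)\ge(d^2-1)h(x)-\epsilon_j .
\]
By (P1) and (P2), $(uw^{r-1})_{V'}\ge(d^2-1)h(V)-\epsilon_j\deg V$. As $a_r(d^2-1)-d\,a_{r-1}(d-1)=d^{r+1}-1$, equation \eqref{arithrel} yields \eqref{onestep}.

Now put $V_0=V$ and $V_{l+1}=\sum_{i\le l}\Psi_{l-i}V_i$, so that $\Phi^lJ(V)=\sum_{i\le l}g^{l-i}J(V_i)$. We have $\sum_{i\le l}\deg V_i=d^{rl}\deg V$, and hence $\sum_{i\le l}(l-i+1)\deg V_i\le2d^{rl}\deg V$. For $s_l=\sum_{i\le l}h(V_i)$, the inequalities \eqref{onestep} give
\[
s_{l+1}\ge d^{r+1}s_l-\epsilon_0d^{rl}\deg V,\qquad h(\Phi^\ell J(V))\ge s_\ell-\epsilon_0d^{r\ell}\deg V.
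\]
The lemma follows by summing a geometric series.
\end{proof}

Combine this with (V1) and with $h(\Zbar_{m,e})\le d^{m(r+1)}M_m^E(e)+O(d^{rm})$. We obtain a constant $C_1$, \emph{independent of $V$}, with the following property. For each $V\in\cV$ there is $C_V$ such that, for all large $m$,
\begin{equation}\label{upper}
\frac{h(V_e)}{\deg V}\le C_1H(e)+C_VM_m^E(e).
\end{equation}
Here $e$ ranges over a dense open subset of a cover of $E'$ on which $V$ is defined.

\subsection{An inequality for torus translates}

\begin{lemma}\label{translates}
Given $p'$, $\Delta$ and $\mu_0>0$, there are a constant $c_2>0$ and integers $D_\ell$, $\ell\ge1$, with the following property. Let $b$ lie in a fixed dense open subset of $\cB$. Let $W_1,\dots,W_{p'}\subset\bP^N_{\Qbar}$ be irreducible varieties of dimension $r$ and degree at most $\Delta$ which meet $\bT$, and assume that
\[
\mu:=\inf_{\sigma\in\bT(\Qbar)}\sum_ih(\sigma W_i)\ge\mu_0 .
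\]
Then for each $\ell$ there is an index $i$ such that, for all $\tau\in\bT(\Qbar)$ outside some hypersurface of degree at most $D_\ell$, the cycle $\Psi_0^\ell(\tau W_i\cdot\Gamma)$ has a component $V$ with
\[
\frac{h(V)}{\deg V}\ge d^\ell\bigl(c_2\mu-h(\tau^{-1})\bigr).
\]
\end{lemma}

\begin{proof}
We take $b$ such that $\Gamma$ is smooth, $g\Gamma\neq\Gamma$, and Lemma \ref{generic}(1) holds for $j=0$. Let $G$ be a component of the variety of chains $(x^{(0)},\dots,x^{(\ell)})$ with $(x^{(k)},x^{(k+1)})\in\Gamma_0$ for all $k$. Both projections $\Gamma_0\to\Gamma$ are finite and the first is flat. So $\dim G=N-1$, and each $x^{(k)}\colon G\to\Gamma$ is finite and surjective. Let $L_k$ be the pullback of $O(1)$ by $x^{(k)}$. Since $g\Gamma\ne\Gamma$, the section $\beta$ of $L_{k+1}-dL_k$ is non-zero on $G$. With $s=d^\ell$, the class $L_\ell-sL_0$ is therefore effective. Put $\delta=L_\ell^{N-1}>0$.

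On $I_i=W_i\times G$, consider the rational map $\sigma=w/x^{(0)}$ to $\bT$. Let $\iota$ be the Segre product of $\sigma^s$ and $x^{(\ell)}$, and let $X_i$ be the closure of its image. The map $\iota$ is generically finite, and
\[
h\circ\iota=s\,h(\sigma)+h(x^{(\ell)}).
\]
It is given by sections of the nef class $sO_{W_i}(1)+sNL_0+L_\ell$, so
\[
\deg\iota\cdot\deg X_i\le\tbinom{N+r-1}{r}\Delta\,(N+1)^{N-1}s^r\delta .
\]
On the other hand, (P2) for $I_i\to G$ gives
\[
\deg\iota\cdot h(X_i)\ge s^{r+1}\bigl(h(\sigma)^{r+1}h(x^{(\ell)})^{N-1}\bigr)_{I_i}
=s^{r+1}\bigl(h(W_i/x^{(0)})\,h(x^{(\ell)})^{N-1}\bigr)_G .
\]
By (P1), the sum over $i$ of the right-hand sides is at least $s^{r+1}\mu\delta$. So for some $i$ we have $h(X_i)/\deg X_i\ge c\,s\mu$, with $c>0$ independent of $\ell$. Theorem \ref{MY} for the squaring map now gives
\begin{equation}\label{toricineq}
s\,h(\sigma)+h(x^{(\ell)})\ge c_2\,s\mu
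\end{equation}
on a dense open set $I_i^*\subset I_i$. The degree of its complement is bounded in terms of $\ell,p',\Delta,\mu_0$.

By the argument for \eqref{dominant}, $\sigma\colon I_i^*\to\bT$ is dominant. All the varieties involved vary in bounded families. So for $\tau$ outside a hypersurface of bounded degree, $\tau W_i\not\subset\Gamma$ and the fiber of $I_i^*$ above $\tau^{-1}$ has dimension $r-1$. The image of this fiber under $x^{(\ell)}$ contains a dense open subset of a component $V$ of $\Psi_0^\ell(\tau W_i\cdot\Gamma)$. We conclude by \eqref{toricineq} and Zhang's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{boundary}]
Let $W_1,\dots,W_p$ be as in Corollary \ref{visible}, and let $j\ge0$ be an integer to be chosen. We apply Lemma \ref{translates} to the $2p$ varieties $W_{i,e}$ and $g_e^jW_{i,e}$, with $\mu_0=c_1$. The constants $c_2$ and $D_\ell$ do not depend on $j$. We have $h(\sigma^{-1})\le Nh(\sigma)$ on $\bT$, and so $h(\sigma)+h(\sigma g_e^j)\ge jh(g_e)/N$. Corollary \ref{visible} gives
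\[
\mu\ge2c_1H(e)+(c_1j/N-2)\,h(g_e).
\]
We make three choices, in this order.
\begin{itemize}
\item Choose $\ell$ with $2c_1c_2d^\ell\ge C_1+1$.
\item Choose $a$ such that $1,g,\dots,g^a$ lie on no hypersurface of degree at most $D_\ell$. This is possible by Lemma \ref{generic}(2), and it remains true for $g_e$ when $e$ is general.
\item Choose $j$ with $c_2(c_1j/N-2)\ge Na$.
\end{itemize}
For general $e$ we can take $\tau$ in Lemma \ref{translates} among $1,g_e,\dots,g_e^a$, so that $h(\tau^{-1})\le Na\,h(g_e)$. We find a variety $V_e$ with
\[
h(V_e)/\deg V_e\ge(C_1+1)H(e).
\]
By (V1), it is the specialization of a member of a fixed finite subset of $\cV$. Comparing with \eqref{upper} gives $H\le(\max_VC_V)\,M_m^E$ for all large $m$.
\end{proof}

\section{From the boundary to the interior}\label{sec:interior}

The goal of this section is the following positivity statement for the family of \S\ref{sec:family}.

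\begin{theorem}\label{big}
We have $(M^{n+1})_S>0$.
\end{theorem}

\textbf{We assume for contradiction that $(M^{n+1})_S=0$.} Let $\cX=S\times\bP^N$, let $\cZ\subset\cX$ be the total space of the family, and let $f$ act fiberwise on $\cX$. The fiberwise canonical height $\h=\lim d^{-\ell}h\circ f^\ell$ is a nef height on $\cX$ and on $\cZ$. By (P2) and continuity, every intersection number on $\cX$ or $\cZ$ which contains $n+1$ factors $M$ vanishes. In the same way
\begin{equation}\label{vanishing}
(\h^{N+1}M^n)_\cX=0,\qquad(\h^{r+1}M^n)_\cZ=(M^{n+1})_S=0 .
\end{equation}
Put $\theta=(h(t)M^n)_S$. Applying (P4) to $\log^+|1/t|$ and using Theorem \ref{boundary}, we see that $\theta\ge\omega>0$. By (P2),
\begin{equation}\label{theta}
(h(t)\,\h^NM^n)_\cX=\theta,\qquad(h(t)\,\h^rM^n)_\cZ=\theta\deg Z.
\end{equation}

\subsection{A variational principle}
The next lemma is a relative form of the argument of \cite{SUZ97,Yua08}; compare \cite[\S5.4]{YZ}.

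\begin{lemma}\label{variational}
Let $\psi$ be a difference of model heights on $\cX$ with $(\psi\,\h^NM^n)_\cX>0$, and let $\cX^*\subset\cX$ be dense and open. Then there are arbitrarily large $m$ such that $f^m(\cZ)$ meets $\cX^*$ and $((\psi\circ f^m)\,\h^rM^n)_\cZ\ge0$.
\end{lemma}

\begin{proof}
Write $\psi=u_1-u_2$, and set $u=\h+\delta u_1$ and $u'=\delta u_2$ for a small rational $\delta>0$. The expression
\[
\bigl((u+RM)^{n+N+1}\bigr)_\cX-(n+N+1)\bigl((u+RM)^{n+N}u'\bigr)_\cX
\]
is a polynomial in $R$ of degree at most $n$. By \eqref{vanishing}, its coefficient of $R^n$ is $\binom{n+N+1}{n}$ times
\[
(u^{N+1}M^n)_\cX-(N+1)(u^Nu'M^n)_\cX=(N+1)\,\delta\,(\psi\,\h^NM^n)_\cX+O(\delta^2),
\]
which is positive for small $\delta$. For large $R$, (P3) gives $\h+\delta\psi+RM\ge0$ on a dense open subset of $\cX^*$.

There are arbitrarily large $m$ for which $f^m(\cZ)$ meets this open set. Otherwise a non-zero form would vanish on $f^m(Z)$ for all large $m$. Its normalized reduction would vanish on $\Zbar_m$, and hence on $g^jW$ for $W\in\cW$ and all large $j$. This contradicts Lemma \ref{generic}(2). For such $m$ we have $d^m\h+\delta\,\psi\circ f^m+RM\ge0$ on $\cZ$. It remains to intersect with $\h^rM^n$ and to use \eqref{vanishing}.
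\end{proof}

\subsection{A test function}
Let $\mathbf a$ be the tuple of functions on $S$ formed by $1$, $2$, $t$ and the non-zero coefficients of $q,g,g^{-1},Q$. For a large integer $C$, put
\[
\varphi(x)=\log^+\frac{|q(x)|^2}{\|\mathbf a\|^C\,|t|\,\|x\|^{2d-2}},\qquad\varphi_k=\min_{0\le i<k}\varphi\circ f^i .
\]
These are expressions as in (P4), and $0\le\varphi_k\le\log^+|1/t|$ at every place.

\begin{lemma}\label{ambient}
For $k\ge1$ we have $([\varphi_k]\,\h^NM^n)_\cX\le d^{-Nk}\theta$.
\end{lemma}

\begin{proof}
We claim that, at each place, $f_s$ is injective on $\{\varphi>0\}$. We have
\[
f(x)\wedge f(x')=q(x)q(x')\,gx\wedge gx'+t\,F(x,x'),
\]
where $F$ is bihomogeneous and vanishes on the diagonal. So the entries of $F$ lie in the ideal generated by the entries of $x\wedge x'$. Suppose that $x$ and $x'$ have norm $1$ and define distinct points with the same image. Dividing by $\|x\wedge x'\|$ gives $|q(x)q(x')|\le\|\mathbf a\|^C|t|$, if $C$ is large in terms of $N$ and $d$. This proves the claim.

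Consequently, at each place, at most one of the $d^{Nk}$ preimages under $f^k$ of a general point has $\varphi_k>0$. Thus $f^k_*[\varphi_k]\le h(t)$. Since $\h=d^{-k}\h\circ f^k$, the lemma follows from (P2) for $f^k\colon\cX\to\cX$, (P1) and \eqref{theta}.
\end{proof}

By Lemma \ref{many} there is a free subvariety, and hence a non-zero admissible cycle $\fc_{m_0}\le\fz_{m_0}$ for some $m_0$. Given $k_0\ge1$, choose $k_1$ as in Lemma \ref{generic}(3) with $a=k_0(d-1)$, and put
\[
\varphi^*=\sum_{k=k_0}^{k_1}d^{rk}\varphi_k .
\]

\begin{lemma}\label{subvariety}
Let $m\ge m_0$ be such that the rational functions occurring in $\varphi^*$ are defined and non-zero at the generic point of $f^m(\cZ)$. Then
\[
([\varphi^*\circ f^m]\,\h^rM^n)_\cZ\ge d^{-r(m_0+1)}\omega .
\]
\end{lemma}

\begin{proof}
Write $\fc_m=\Phi^{m-m_0}\fc_{m_0}=\sum n_YY$; its degree is at least $d^{r(m-m_0)}$. Each $Y$ is isomorphic to some $P_A$. The map $\phi_m$ identifies the generic fiber of $Y\to A$ with a line contained in no $g^{-i}\Gamma$, $i\ge0$. This line has at most $k_0(d-1)$ points on $\bigcup_{i<k_0}g^{-i}\Gamma$. By the choice of $k_1$, it has a point $y$ for which the least $k\ge0$ with $g^ky\in\Gamma$ lies in $[k_0,k_1]$. Call this index $k(Y)$. The closure of $y$ is a free subvariety $A_Y$ of $\fz_{m+k(Y)}$, and
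\begin{equation}\label{outside}
\phi_i(A_Y)\not\subset\Gamma\quad\text{for } m\le i<m+k(Y).
\end{equation}
As $A_Y$ maps onto $A$ and $\xi-L$ is nef, we have $\deg A_Y\ge\deg A$, so $\deg P_{A_Y}\ge\deg Y$. The cycles
\[
\mathfrak d_k=\sum_{k(Y)=k}n_YP_{A_Y}\le\Phi^{k+1}\fc_m
\]
are therefore admissible, and $\sum_k\deg\mathfrak d_k\ge d^{r(m-m_0)}$.

Let $\ell>m+k_1$. By \eqref{admissible}, the cycle $\Phi^{\ell-m-k-1}\mathfrak d_k\le\fz_\ell$ has degree $d^{r(\ell-m-k-1)}\deg\mathfrak d_k$. Each of its components maps onto some $A_Y$ with $k(Y)=k$. Consider the normalized closure of the graph of $(f^0,\dots,f^\ell)|_\cZ$ in $\overline S\times(\bP^N)^{\ell+1}$. Its prime divisors above $E$, weighted by the order of $\varpi$, push forward to $\fz_\ell$. Along those which lie over $\Phi^{\ell-m-k-1}\mathfrak d_k$, the term $\log\|\mathbf a\|$ has order $0$. By \eqref{outside}, the order of $\varphi_k\circ f^m$ along them is then $\ord t\ge\ord\varpi$. Hence (P4) and (P2) give, for every $m'$,
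\begin{align*}
\bigl([\varphi^*\circ f^m]\,(d^{-\ell}h\circ f^\ell)^rM_{m'}^n\bigr)_\cZ
&\ge d^{-r\ell}\sum_kd^{rk}d^{r(\ell-m-k-1)}\deg\mathfrak d_k\cdot\bigl((M^E_{m'})^n\bigr)_E\\
&\ge d^{-r(m_0+1)}\bigl((M^E_{m'})^n\bigr)_E .
\end{align*}
Now let $\ell$ and $m'$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{big}]
Since $r<N$, Lemma \ref{ambient} gives $([\varphi^*]\,\h^NM^n)_\cX\le2d^{-k_0}\theta$. So Lemma \ref{variational} applies to $\psi=3d^{-k_0}h(t)-[\varphi^*]$. Together with Lemma \ref{subvariety} and \eqref{theta}, it yields
\[
d^{-r(m_0+1)}\omega\le3d^{-k_0}\theta\deg Z .
\]
The numbers $m_0$, $\omega$ and $\theta$ do not depend on $k_0$, and $\omega>0$. Letting $k_0\to\infty$ gives a contradiction.
\end{proof}

\section{Proof of the gap principle and its applications}\label{sec:proofs}

\begin{proposition}\label{family}
Let $S$ be as in \S\ref{sec:family}. There are a dense open set $S^*\subset S$ and $c>0$ such that $M(s)\ge c\,(h(f_s)+h(2))$ for all $s\in S^*(\Kbar)$, whenever $K$ is $\bQ$ or a function field of characteristic zero.
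\end{proposition}

\begin{proof}
Let $u$ be the model height $h(f_s)+\log2$. By Theorem \ref{big} there is a rational $c>0$ such that $(M_m^{n+1})_S>(n+1)(M_m^n\cdot2cu)_S$ for all large $m$. Fix such an $m$ for which the error in \eqref{tate} is at most $c\,(h(f_s)+h(2))$. By (P3),
\[
M_m(s)\ge2c\,(h(f_s)+h(2))
\]
on a dense open set when $K=\bQ$. The section provided by (P3) is defined over $\Qbar$, hence over the constants of any function field $K$ of characteristic zero. So the same inequality holds for $\Kbar$-points outside its zero locus, with no additive error. We conclude by \eqref{tate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Consider the triples $(b,t,X)$ such that $f_{b,t}\in\End$ and $X$ is irreducible, of degree at most $D$ and of dimension strictly between $0$ and $N$. They form a finite union of quasi-projective varieties. By Proposition \ref{family} and noetherian induction, this set is a finite union of irreducible locally closed pieces. Each piece either satisfies the inequality of the proposition at all its points, or fails to dominate $\cB\times\bA^1$. Remove from $\cB\times\bA^1$ the closures of the images of the pieces of the second kind. The conjugates of the remaining endomorphisms $f_{b,t}$ form a dense constructible subset of $\End$, stable under conjugation. Let $U$ be the intersection of the Galois conjugates of its interior. Every $f\in U(\Kbar)$ is conjugate to one of the remaining maps $f_{b,t}$, and $h(f_{b,t})+h(2)\ge h^+(f)$.
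\end{proof}

\begin{proof}[Proof of Theorem \ref{bogomolov}]
We prove the statement for closed sets $X$ of dimension at most $r<N$, by induction on $r$ and for all $D$ at once. The case $r=0$ is trivial. So let $X$ be irreducible of dimension $r\ge1$, and let $f$ lie in the open set of Theorem \ref{gap}. We may assume that $h^+(f)>0$, since otherwise there is nothing to count. After conjugation we may assume that $h(f)\le2h^+(f)$. Then
\[
h(f)+h(2)\le3h^+(f)\le3c^{-1}\h_f(X).
\]
By Theorem \ref{MY}, the points of $X$ with $\h_f(x)<c(r)\,c\,h^+(f)$ lie in a closed set of dimension less than $r$ and of degree at most $D'=D'(N,d,D)$. We apply the induction hypothesis with $D'$ and intersect the two open sets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mm}]
Suppose that $f\in U(\bC)$ has $B+1$ distinct preperiodic points on a hypersurface of degree at most $D$. Once their periods and preperiods are fixed, the existence of such a map, hypersurface and points is expressed by finitely many polynomial equations and inequations over $\bQ$. So there is a solution over $\Qbar$. This contradicts Theorem \ref{bogomolov}, as preperiodic points have canonical height zero and $h^+(f)\ge\log2$.
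\end{proof}

\end{document}
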